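# Curves on very general abelian varieties have superpolynomial genus and at least quadratic gonality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for large $g$, every curve on the generic principally polarized abelian variety of dimension $g$ has geometric genus at least $g^{(\log g)/10}$, in every characteristic. Thus the generic abelian variety is not a quotient of a Jacobian of polynomially bounded dimension. The best previous bound was quadratic. Over $\mathbb C$ we also prove that every such curve has gonality at least $(g-1)(g-2)/4+2$. The best previous bound was linear.

## 1. Introduction

We write ppav for principally polarized abelian variety. The genus and gonality of an integral curve are those of its normalization. Logarithms are natural.

### 1.1 Previous results

Every abelian variety is a quotient of a Jacobian. Let $\gamma(g)$ be the least dimension of a Jacobian that surjects onto the generic ppav of dimension $g$. Equivalently, $\gamma(g)$ is the least genus of a curve on it.

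Over $\mathbb C$, Pirola [P2] proved in 1995 that
$$\gamma(g)\ge g(g-1)/2+1\qquad(g\ge4).$$
The known upper bounds are powers of $g!$. Tsimerman [T, Question 1.1] asks for $\gamma(g)$ over any algebraically closed field, and notes that there is not even a conjecture for its growth. In particular, it was not known whether $\gamma(g)$ is polynomially bounded. Pirola's bound is still the one used in [A]. Engel and Schreieder [ES] recently proved an exponential lower bound for the *degree* of such curves, which does not give one for the genus.

Bastianelli, De Poi, Ein, Lazarsfeld and Ullery [BDELU] asked the parallel question for the least gonality of a curve on a very general complex ppav, that is, its covering gonality. Building on Pirola [P1], Voisin [V] proved a logarithmic lower bound. Martin [Ma] proved a linear one, $\lceil 2g/3+1\rceil$ in its strongest form; see also the survey [CM]. For the degree of irrationality, the best lower bound was $(3g+1)/2$ [CMNP].

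### 1.2 New results

**Theorem A.** *Let $A$ be the geometric generic ppav of dimension $g$ over an algebraically closed field of any characteristic, or a very general complex ppav of dimension $g$. Suppose a smooth connected projective curve of genus $h$ maps nonconstantly to $A$, and put $n=2h-2$. Then for every integer $\nu\ge1$ with $2\cdot11^\nu<g$,*
$$n\,\bigl(4\nu\log(16n^3)\bigr)^{\nu/2}\ \ge\ 11^{\nu(\nu-1)/4}.\tag{1}$$
*Consequently*
$$\log\gamma(g)\ \ge\ \frac{(\log g)^2}{4\log 11}-O(\log g\,\log\log g),$$
*and $\gamma(g)\ge g^{(\log g)/10}$ for all sufficiently large $g$.*

A complex ppav is *Hodge generic* if its Mumford–Tate group is $\mathrm{GSp}_{2g}$.

**Theorem B.** *Let $g\ge2$, and let $T\subset\mathcal A_g$ be an irreducible complex subvariety containing a Hodge generic point. If the very general member of $T$ contains a curve of gonality at most $k$, then*
$$\dim T\le 2g+2k-5.$$
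*In particular, the covering gonality and the degree of irrationality of a very general complex ppav of dimension $g$ are at least*
$$\frac{(g-1)(g-2)}4+2.$$

The dimension bound is sharp for $2\le k\le(g+2)/2$, since Jacobians of $k$-gonal curves attain it. The case $k=2$ is due to Naranjo and Pirola [NP]. The last assertion improves the known bound on covering gonality for $g\ge6$, and on the degree of irrationality for $g\ge9$. The least genus and least gonality are isogeny invariants, so over $\mathbb C$ the lower bounds hold for every polarization type.

These theorems show that the genus is not polynomially bounded and that the gonality is not linearly bounded. They do not determine either exact order of growth. We have not optimized the constants in (1), which improves on Pirola's bound only for very large $g$.

### 1.3 Method

Our method shares general themes with the approach of Muñiz-Brea [MB] to Lagrangian cobordism, which builds on Sheridan–Smith [SS]. There, relations between cycles are controlled by constant differential forms. One-forms on the tropical base give an Albanese invariant. Forms of higher degree on the linear space of deformations give bounds in the style of Mumford and Roitman.

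We apply constant forms to curves, using the periods of the abelian variety as deformation parameters. For Theorem A, we pull back constant forms of all degrees along the tropical Albanese map of a degenerate curve. They lie in an *algebra* of harmonic functions on the dual graph. If the graph is small, this algebra has more partitions of unity than the periods allow. For Theorem B, we use a single constant two-form on the loci where two rows of the period matrix are fixed.

Several other ideas are borrowed. Treating tropical lengths as vectors over $\mathbb Q$ appears in work of Kontsevich and Zharkov [Z], and multiparameter degenerations of curves are central to [EGFS]. The ball-growing and sprinkling arguments in §2 are standard devices of combinatorics. The loci in §4 imitate Pirola's specialization to a fixed abelian surface factor [P1]. Deducing submersivity from Ax–Schanuel follows the treatment of the Betti map by André–Corvaja–Zannier and Gao [ACZ, G2].

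## 2. A theorem on metric graphs

Let $\Gamma$ be a finite connected graph with edge lengths $\ell_e>0$. Loops and multiple edges are allowed. Write $\bar e$ for the reverse of an oriented edge $e$.

We identify $H=H_1(\Gamma,\mathbb Q)$ with the space of *flows*. These are the functions $a$ on oriented edges with $a(\bar e)=-a(e)$ whose sum over the edges leaving any vertex is zero. The edge-length pairing is
$$\langle a,b\rangle=\sum_{e\text{ unoriented}}\ell_e\,a(e)b(e).$$
It takes values in the finite-dimensional $\mathbb Q$-vector space $W\subset\mathbb R$ spanned by the lengths. All linear algebra in this section is over $\mathbb Q$.

**Theorem C.** *Suppose $H=V\oplus V'$ with $V\ne0$ and $\langle V,V'\rangle=0$. Suppose that for every nonzero $\lambda\in V$ the map $\langle\lambda,\cdot\rangle:V\to W$ has rank at least $r$. Then the number $n$ of vertices of $\Gamma$ satisfies (1) for every integer $\nu\ge1$ with $2\cdot11^\nu<r$.*

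The proof occupies the rest of this section.

### 2.1 The rank pseudometric

Let $\pi:H\to V$ be the projection along $V'$, and put $\Lambda=\pi(H_1(\Gamma,\mathbb Z))$. Let $\tilde\Gamma\to\Gamma$ be the corresponding connected cover with group $\Lambda$, and let $\tilde X$ be its vertex set. We write the free action of $\Lambda$ as $x\mapsto x+\lambda$. A closed walk of class $c$ lifts to a walk from some $x$ to $x+\pi c$.

There are maps $p_x\in\operatorname{Hom}(V,W)$, for $x\in\tilde X$, such that
$$p_y(v)-p_x(v)=\ell_e\,v(e)\quad\text{for each edge $e$ from $x$ to $y$.}\tag{2}$$
Indeed, the sum of the right side along a lift of $c$ is $\langle c,v\rangle=\langle\pi c,v\rangle$, which vanishes when the lift is closed. The same computation gives $p_{x+\lambda}-p_x=\langle\lambda,\cdot\rangle$.

Put
$$d(x,y)=\operatorname{rank}(p_x-p_y),\qquad B(x,\rho)=\{y\in\tilde X:d(x,y)\le\rho\}.$$
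This is a $\Lambda$-invariant, integer-valued pseudometric. Adjacent vertices are at distance at most $1$, and $d(x,x+\lambda)\ge r$ for $\lambda\neq0$. Hence
$$|B(x,\rho)|\le n\quad\text{whenever }2\rho<r.\tag{3}$$

### 2.2 An algebra of harmonic functions

Let $R=\bigwedge^\bullet W$, with graded pieces $R_i$ and $R_{-1}=0$. From now on $\ell_e$ is regarded as an element of $R_1$, so $\ell_e^2=0$.

A *jet of degree $i$* at $x\in\tilde X$ is a pair $(f,(j_e))$. It consists of a *value* $f\in R_i$ and *currents* $j_e\in R_{i-1}$, indexed by the edges leaving $x$, with $\sum_e j_e=0$. If the first factor has degree $i$, define
$$(f,(j_e))\cdot(f',(j'_e))=\bigl(ff',\ (j_ef'+(-1)^ifj'_e)\bigr).$$
The jets at $x$ form an associative graded algebra, which contains $R$ as the jets with zero currents. Two properties follow directly from the formula.

* **(J1)** A jet of degree one has square zero.
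* **(J2)** The jets with value zero form a two-sided ideal of square zero.

For $\Omega\subset\tilde X$, a *harmonic function* on $\Omega$ is a choice of jet at each vertex of $\Omega$ such that
$$j_{\bar e}=-j_e,\qquad f(y)-f(x)=\ell_e\,j_e\tag{4}$$
for every edge $e$ from $x\in\Omega$ to $y\in\Omega$. Let $\mathcal H(\Omega)$ be the graded space of harmonic functions. Equality, vanishing and support always refer to whole jets unless we say "value".

**Lemma 1.** (a) *$\mathcal H(\Omega)$ is an algebra under the pointwise product, and contains $R$ as the constants.*

(b) *If $G\in\mathcal H(\Omega)$ vanishes on $Z\subset\Omega$ and $F\in\mathcal H(\Omega\setminus Z)$, then $GF$, extended by zero, belongs to $\mathcal H(\Omega)$.*

*Proof.* (a) Fix an edge of length $\ell$ from $x$ to $y$. Let two homogeneous functions have values $f,f'$ at $x$ and currents $j,j'$ along the edge, with $f\in R_i$. Since $\ell^2=0$ and $j\ell=(-1)^{i-1}\ell j$, we have
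$$(f+\ell j)(f'+\ell j')=ff'+\ell\bigl(jf'+(-1)^ifj'\bigr),$$
$$j(f'+\ell j')+(-1)^i(f+\ell j)j'=jf'+(-1)^ifj'.$$
These are the two conditions (4) for the product.

(b) Only an edge $e$ from $x\in\Omega\setminus Z$ to $y\in Z$ needs checking. By (4), $G$ has value zero at $x$ and current zero along $e$. The same is then true of $GF$. ∎

Suppose $\Omega$ is $\Lambda$-invariant. For $F\in\mathcal H(\Omega)$ of finite support, define $\operatorname{Tr}F\in\mathcal H(\Omega)$ by
$$(\operatorname{Tr}F)(x)=\sum_{\lambda\in\Lambda}F(x-\lambda).$$
The operator $\operatorname{Tr}$ commutes with left and right multiplication by invariant functions. For invariant $Z\subset\Omega$, put
$$\mathfrak a(Z,\Omega)=\{\omega\in R:\ \operatorname{Tr}F=\omega\text{ on }Z\text{ for some finitely supported }F\in\mathcal H(\Omega)\}.$$
Put $\mathfrak a(\Omega)=\mathfrak a(\Omega,\Omega)$. These are homogeneous ideals of $R$. The ideal $\mathfrak a=\mathfrak a(\tilde X)$ consists of the constants that admit a harmonic "partition of unity".

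**Lemma 2.** $\mathfrak a(Z,\Omega)\cdot\mathfrak a(\Omega\setminus Z)\subset\mathfrak a(\Omega)$.

*Proof.* Let $F\in\mathcal H(\Omega)$ and $F'\in\mathcal H(\Omega\setminus Z)$ have finite support, with $\operatorname{Tr}F=\omega$ on $Z$ and $\operatorname{Tr}F'=\omega'$ on $\Omega\setminus Z$. The invariant function $G=\omega-\operatorname{Tr}F$ vanishes on $Z$. By Lemma 1(b), $GF'\in\mathcal H(\Omega)$. On all of $\Omega$,
$$\operatorname{Tr}(F\omega'+GF')=(\operatorname{Tr}F)\,\omega'+G\omega'=\omega\omega'.\qquad∎$$

### 2.3 Measuring ideals

Let $m=\dim W$. For a graded subspace $I\subset R$ and $t\in[0,1]$, define its *defect*
$$\delta_t(I)=\sum_{i=0}^m t^i(1-t)^{m-i}\dim\bigl(R_i/(I\cap R_i)\bigr).$$
Enlarging $I$ can only lower the defect, and
$$\delta_t(I\cap I')\le\delta_t(I)+\delta_t(I').\tag{5}$$

A basis $w_1,\dots,w_m$ of $W$ gives monomials $w_T\in R$ for $T\subset\{1,\dots,m\}$. Let $\mathbf T_t$ be the random subset containing each index independently with probability $t$. For any basis,
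$$\delta_t(I)\le\Pr(w_{\mathbf T_t}\notin I).\tag{6}$$

**Lemma 3.** *Let $I_1,\dots,I_k$ be homogeneous ideals, and let $t_i\ge0$ satisfy $\sum t_i\le t\le1$. Then $\delta_t(I_1\cdots I_k)\le\sum_i\delta_{t_i}(I_i)$.*

*Proof.* Fix a basis, and give $w_T$ the weight $\sum_{i\in T}2^i$. Distinct monomials have distinct weights, and weights add in nonzero products. Let $\operatorname{in}(I)$ be the family of sets $T$ for which $w_T$ is the monomial of largest weight in some nonzero homogeneous element of $I$. Gaussian elimination in each degree gives
$$\delta_t(I)=\Pr(\mathbf T_t\notin\operatorname{in}(I)).$$

Suppose $T_0,\dots,T_k$ are disjoint, and $w_{T_i}$ is the leading monomial of a homogeneous $f_i\in I_i$ for each $i\ge1$. The product $w_{T_0}f_1\cdots f_k$ shows that $T_0\cup\dots\cup T_k\in\operatorname{in}(I_1\cdots I_k)$.

Now place each index independently in at most one of the sets: in $T_i$ with probability $t_i$ for $i\geq1$, and in $T_0$ with probability $t-\sum t_i$. For $i\geq1$ the set $T_i$ is distributed as $\mathbf T_{t_i}$, and the union of all the sets is distributed as $\mathbf T_t$. The union bound proves the lemma. ∎

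### 2.4 The periods force $\mathfrak a$ to be small

**Lemma 4.** $\delta_{1/4}(\mathfrak a)\ge2/3$.

*Proof.* Put $\mathfrak a_i=\mathfrak a\cap R_i$. Let $\omega\in\mathfrak a_i$, and write $\omega=\operatorname{Tr}F$ with $F$ of degree $i$. For $\xi\in V^*$ define the harmonic function
$$F_\xi(x)=\sum_{\lambda\in\Lambda}\xi(\lambda)F(x-\lambda).$$
It satisfies $F_\xi(x+\mu)=F_\xi(x)+\xi(\mu)\omega$ for $\mu\in\Lambda$. Its currents are therefore invariant, and descend to a flow $J\in H\otimes R_{i-1}$ on $\Gamma$.

Extend the pairing by $\langle c,a\otimes\eta\rangle=\langle c,a\rangle\wedge\eta$. Summing (4) along lifts of closed walks, and using linearity, gives
$$\langle c,J\rangle=\xi(\pi c)\,\omega\qquad(c\in H).$$
For $c\in V$, orthogonality lets us replace $J$ by $(\pi\otimes1)J$. So the image of the linear map
$$V\otimes R_{i-1}\to V^*\otimes R_i,\qquad J\mapsto\langle\cdot,J\rangle,$$
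contains $V^*\otimes\mathfrak a_i$. Since $V\ne0$, this gives $\dim\mathfrak a_i\le\dim R_{i-1}$. Hence
$$1-\delta_t(\mathfrak a)\le\sum_{i=1}^m t^i(1-t)^{m-i}\binom m{i-1}\le\frac t{1-t}.$$
Take $t=1/4$. ∎

### 2.5 Separating two balls

For $X,Y\subset\tilde X$, let $\operatorname{Sep}(X,Y)$ be the set of $\omega\in R$ for which some $F\in\mathcal H(\tilde X)$ equals $\omega$ on $X$ and vanishes on $Y$. This is a homogeneous ideal. We have $\operatorname{Sep}(X,\emptyset)=R$, and Lemma 1(a) gives
$$\operatorname{Sep}(X,Y)\operatorname{Sep}(X,Y')\subset\operatorname{Sep}(X,Y\cup Y').\tag{7}$$

**Lemma 5.** *Let $\rho\geq1$ be an integer and suppose $d(z,y)=8\rho$. Let $X\subset B(z,2\rho)$ and $Y\subset B(y,2\rho)$ be finite. Then for $t\in[0,1]$,*
$$\delta_t(\operatorname{Sep}(X,Y))\le4(|X|+|Y|)\,e^{-t\rho}.$$

*Proof.* Let $U\subset W$ be the image of $p_z-p_y$, so that $\dim U=8\rho$. Choose a complement $W=U\oplus W'$ and a linear map $\sigma:U\to V$ with $(p_z-p_y)\sigma=\mathrm{id}_U$.

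For $u\in U$, let $a(u)$ be the function of degree one with value $(p_x-p_y)(\sigma u)$ at $x$ and current $(\sigma u)(e)$ along $e$. It is harmonic by (2). Put $b(u)=u-a(u)$. The value of $b(u)$ at $x$ is $(p_z-p_x)(\sigma u)$.

Let $E=\bigwedge^\bullet(U_a\oplus U_b\oplus W')$, where $U_a$ and $U_b$ are copies of $U$. Define algebra homomorphisms
$$R\xrightarrow{\ \Delta\ }E\xrightarrow{\ \phi\ }\mathcal H(\tilde X)$$
that fix $W'$ and satisfy
$$\Delta u=u_a+u_b,\qquad\phi(u_a)=a(u),\qquad\phi(u_b)=b(u).$$
The map $\phi$ exists by (J1), and $\phi\Delta\omega=\omega$ for all $\omega\in R$. Let $\Pi$ project $E$ onto the sum of its multigraded pieces whose $U_a$-degree is at least their $U_b$-degree. Put
$$F_\omega=\phi\,\Pi\,\Delta\,\omega.$$
The map $\omega\mapsto F_\omega$ is linear, preserves degree, and involves no choice of basis.

Fix $x\in Y$, and let $I_x$ be the graded subspace of those $\omega$ for which $F_\omega$ vanishes at $x$. The map $(p_x-p_y)\sigma$ has rank at most $2\rho$. So $U$ has a basis consisting of $6\rho$ *good* vectors, which lie in its kernel, and $2\rho$ other vectors, which we call *bad*. Extend this by a basis of $W'$.

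Let $\omega$ be a monomial with $\alpha$ good and $\beta$ bad factors, where $\alpha-\beta\ge3$. Each term of $\Pi\Delta\omega$ has at least $(\alpha+\beta)/2$ factors from $U_a$. At least $(\alpha-\beta)/2>1$ of these are good. The image of the term under $\phi$ thus has two factors with value zero at $x$, so it vanishes at $x$ by (J2). Hence $\omega\in I_x$.

For the random monomial $w_{\mathbf T_t}$, the counts $\alpha$ and $\beta$ are independent binomial variables. By (6) and Markov's inequality,
$$\delta_t(I_x)\le\Pr(\alpha-\beta\le2)\le4\,\mathbb E[2^{\beta-\alpha}]=4(1+t)^{2\rho}(1-t/2)^{6\rho}\le4e^{-t\rho}.$$

For $x\in X$, let $I_x$ consist of those $\omega$ for which $\omega-F_\omega=\phi(1-\Pi)\Delta\omega$ vanishes at $x$. The same argument, with $U_b$ and $(p_z-p_x)\sigma$, gives the same bound.

Finally, $\operatorname{Sep}(X,Y)$ contains $\bigcap_{x\in X\cup Y}I_x$. Apply (5). ∎

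### 2.6 Proof of Theorem C

Put
$$\theta=\log(16n^3),\qquad\kappa_s=\Bigl(\frac{11^s}{4\nu\theta}\Bigr)^{1/2},\qquad N_s=\kappa_0\cdots\kappa_{s-1},\qquad N_0=1.$$
Inequality (1) says exactly that $n\ge N_\nu$. Suppose instead that $n<N_\nu$. We will show that $\delta_{1/4}(\mathfrak a)\le1/2$, contradicting Lemma 4.

For $0\le s\le\nu$ define the invariant sets
$$\Omega_s=\{x\in\tilde X:\ |B(x,11^i)|\ge N_i\text{ for all }0\le i\le s\}.$$
Then $\Omega_0=\tilde X$, and $\Omega_\nu=\emptyset$ by (3). So the sets $Z_s=\Omega_s\setminus\Omega_{s+1}$, for $0\le s<\nu$, partition $\tilde X$.

In Steps 1–3, fix $s$ with $Z_s\ne\emptyset$, and put $\rho=11^s$ and $t_s=\theta/\rho$. Note that $r>22\rho$ and $\kappa_s^2t_s=1/(4\nu)$. Call a set *separated* if its distinct points are at distance greater than $2\rho$.

**Step 1: packing.** *If $z\in Z_s$, every separated subset $P$ of $\Omega_s\cap B(z,10\rho)$ has $|P|<\kappa_s$.*

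The balls $B(y,\rho)$ for $y\in P$ are disjoint, and each has at least $N_s$ points. They lie in $B(z,11\rho)$, which has fewer than $N_{s+1}=\kappa_sN_s$ points. This proves the claim. Taking $P=\{z\}$ gives $\kappa_s>1$, and so $t_s\le\kappa_st_s\le1/(4\nu)$.

**Step 2: colouring.** Choose a maximal $\Lambda$-invariant separated subset $\mathcal N_s\subset Z_s$. Each orbit is separated, so maximality implies that the balls $B(z,2\rho)$ with $z\in\mathcal N_s$ cover $Z_s$.

Join two distinct orbits in $\mathcal N_s$ if they contain points at distance at most $10\rho$. By Step 1, an orbit and its neighbours together number fewer than $\kappa_s$. Greedy colouring therefore gives a proper colouring of the orbits with fewer than $\kappa_s$ colours. Distinct points of the same colour are at distance greater than $10\rho$. This includes points in the same orbit, since $r>22\rho$.

Let $P_{s,c}$ be a set of representatives for the orbits of colour $c$. Partition $Z_s$ into invariant sets $Z_{s,c}$ so that each point of $Z_{s,c}$ is within $2\rho$ of a point of colour $c$.

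**Step 3: one colour.** We claim that
$$\delta_{\kappa_st_s}\bigl(\mathfrak a(Z_{s,c},\Omega_s)\bigr)\le8n^2e^{-\theta}\,|P_{s,c}|.\tag{8}$$

For $z\in P_{s,c}$, put
$$\Sigma_z=\{y\in\Omega_s:d(y,z)=8\rho\},\qquad\mathfrak b_z=\operatorname{Sep}(B(z,2\rho),\Sigma_z).$$
Choose a maximal separated subset $\{y_1,\dots,y_k\}$ of $\Sigma_z$. The balls $B(y_i,2\rho)$ cover $\Sigma_z$. We have $k<\kappa_s$ by Step 1, and $k\le n$ by (3). By Lemma 5 and (3), each ideal $\operatorname{Sep}(B(z,2\rho),B(y_i,2\rho))$ has defect at most $8ne^{-\theta}$ at the parameter $t_s$. Then (7) and Lemma 3 give
$$\delta_{\kappa_st_s}(\mathfrak b_z)\le8n^2e^{-\theta}.$$
By (5), it remains to show that $\bigcap_{z\in P_{s,c}}\mathfrak b_z\subset\mathfrak a(Z_{s,c},\Omega_s)$.

Let $\omega$ lie in this intersection. For each $z$, choose a harmonic function equal to $\omega$ on $B(z,2\rho)$ and vanishing on $\Sigma_z$. Restrict it to $\Omega_s$, replace it by zero outside $B(z,8\rho)$, and call the result $F_z$.

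Consider an edge with both ends in $\Omega_s$ that leaves $B(z,8\rho)$. Its inner end is at distance exactly $8\rho$ from $z$, so it lies in $\Sigma_z$. Thus $F_z$ vanishes at both ends. It follows that $F_z\in\mathcal H(\Omega_s)$, and $F_z$ has finite support by (3).

Now let $x\in Z_{s,c}$. It is within $2\rho$ of one point of colour $c$, and hence at distance greater than $8\rho$ from every other point of that colour. Therefore $\operatorname{Tr}\bigl(\sum_zF_z\bigr)=\omega$ at $x$. This proves (8).

**Step 4: all scales and colours.** Remove the sets $Z_{s,c}$ from $\tilde X$ one at a time, in order of increasing $s$. Just before $Z_{s,c}$ is removed, the remaining set $\Omega$ satisfies $Z_{s,c}\subset\Omega\subset\Omega_s$. Restriction of functions gives $\mathfrak a(Z_{s,c},\Omega_s)\subset\mathfrak a(Z_{s,c},\Omega)$. Since $\mathfrak a(\emptyset)=R$, repeated use of Lemma 2 gives
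$$\prod_{s,c}\mathfrak a(Z_{s,c},\Omega_s)\subset\mathfrak a.$$

There are fewer than $\kappa_s$ colours at scale $s$, so
$$\sum_{s,c}\kappa_st_s\le\sum_s\kappa_s^2t_s\le\tfrac14.$$
The points of all the sets $P_{s,c}$ lie over distinct vertices of $\Gamma$, so $\sum_{s,c}|P_{s,c}|\le n$. Lemma 3 and (8) now give
$$\delta_{1/4}(\mathfrak a)\le8n^3e^{-\theta}=\tfrac12.$$
This contradicts Lemma 4. ∎

## 3. Proof of Theorem A

Let $k_0$ be the ground field. The Hahn series field $K=k_0((t^{\mathbb R}))$ is algebraically closed and complete, with value group $\mathbb R$. We use three standard facts about abelian varieties over $K$.

* **(U1)** [BL; BR, §4] Uniformization attaches to an abelian variety $A$ a period lattice $M_A$, a character lattice $X_A$, and a nondegenerate pairing $\langle\,,\rangle_A:M_A\times X_A\to\mathbb R$. Both lattices have rank equal to the toric rank of $A$, which is at most $\dim A$. A homomorphism $\beta:A\to A'$ induces adjoint maps $\beta_*:M_A\to M_{A'}$ and $\beta^*:X_{A'}\to X_A$, functorially and additively in $\beta$.
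* **(U2)** [BL, §2] Let $q$ be a positive definite real symmetric $g\times g$ matrix. The quotient of $\mathbb G_m^g$ by the lattice generated by the columns of $(t^{q_{ij}})$ is a ppav. Both of its lattices are $\mathbb Z^g$, and its pairing is $q$.
* **(U3)** [BR, Theorem 1.3] Let $C$ be a smooth projective curve with Jacobian $J$, and let $\Gamma$ be the metrized dual graph of a semistable model. Then $M_J\cong X_J\cong H_1(\Gamma,\mathbb Z)$, and $\langle\,,\rangle_J$ is the edge-length pairing.

**A test variety.** Choose a positive definite $q$ whose entries $q_{ij}$, for $i\le j$, are linearly independent over $\mathbb Q$. Let $A_q$ be the ppav given by (U2). Then
$$\lambda^{\mathsf T}q\,\chi\ne0\quad\text{for all nonzero }\lambda,\chi\in\mathbb Q^g.\tag{9}$$
Indeed, vanishing would force the polynomial $(\sum\lambda_ix_i)(\sum\chi_jx_j)$ to be zero.

It follows that $A_q$ is simple. Otherwise it is isogenous to a product of two nonzero abelian varieties. Both have positive toric rank, because $A_q$ has toric rank $g$. A nonzero period of one factor and a nonzero character of the other then contradict (9).

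**Curves on the test variety.** Let $\nu\geq1$ satisfy $2\cdot11^\nu<g$, and let a curve $C$ of genus $h$ map nonconstantly to $A_q$. By simplicity, the induced homomorphism $\beta:J\to A_q$ is surjective, so $h\ge g\geq 2$. The dual graph $\Gamma$ of the stable model of $C$ has at most $2h-2$ vertices.

By Poincaré reducibility, $\beta$ has a right inverse up to isogeny. After tensoring with $\mathbb Q$, the map $\beta_*$ is therefore surjective and $\beta^*$ is injective. In $H=H_1(\Gamma,\mathbb Q)$ put
$$V=\operatorname{im}\beta^*,\qquad V'=\ker\beta_*.$$
By (U1) and (U3), these subspaces are orthogonal and have complementary dimensions. The pairing is positive definite, so $H=V\oplus V'$.

If $0\ne\lambda\in V$, then $\beta_*\lambda\neq0$ and
$$\langle\lambda,\beta^*\chi\rangle=\langle\beta_*\lambda,\chi\rangle_{A_q}.$$
By (9), this is an injective function of $\chi\in\mathbb Q^g$. So Theorem C applies with $r=g$. The left side of (1) increases with $n$, so (1) holds for $n=2h-2$.

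**Passage to the generic variety.** Let $h_0$ be the least genus of a curve on $A_q$. Let $M$ be the irreducible moduli scheme over $k_0$ of $g$-dimensional ppavs with symplectic level structure, of level at least $3$ and prime to the characteristic. Fix a relatively ample line bundle on its universal family.

For $h\ge0$ and $d>0$, let $M_{h,d}\subset M$ be the locus whose geometric fibres receive a stable map of arithmetic genus $h$ and degree $d$. It is closed, because the stack of stable maps is proper over $M$ in any characteristic [AO].

Such a stable map is nonconstant on some component, and that component has geometric genus at most $h$. So if $h<h_0$, the locus $M_{h,d}$ misses the point defined by $A_q$ with any level structure. The generic point of $M$, and over $\mathbb C$ a very general point, lie outside this countable family of proper closed subsets. Every curve on the corresponding abelian variety has genus at least $h_0$, which proves (1).

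**The asymptotic bound.** Take $\nu$ maximal, so that $\nu=\log g/\log11+O(1)$. If $\log n>(\log g)^2$, there is nothing to prove. Otherwise $\log(4\nu\log(16n^3))=O(\log\log g)$, and the bound follows by taking logarithms in (1). The final assertion holds because $4\log11<10$. ∎

## 4. Proof of Theorem B

This section is independent of §§2–3, and its notation is local. We work over $\mathbb C$.

### 4.1 The transcendence input

Let $M$ be the moduli space of $g$-dimensional ppavs with symplectic level $3$ structure. Let $\mathcal A\to M$ be the universal family and $\mathcal A^m$ its $m$-th fibre power. Let
$$\mathbf u:\mathfrak H_g\times(\mathbb C^g)^m\to\mathcal A^m$$
be the uniformization, in which the fibre of $\mathcal A$ at $\tau$ is $\mathbb C^g/(\mathbb Z^g+\tau\mathbb Z^g)$.

Gao's mixed Ax–Schanuel theorem for mixed Shimura varieties of Kuga type [G2] has the following special case.

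> **(AS)** Let $Y\subset\mathcal A^m$ be an irreducible closed subvariety, and let $L$ be an affine subspace of $\mathrm{Sym}_g(\mathbb C)\times(\mathbb C^g)^m$. Let $F$ be an irreducible analytic component of $L\cap\mathbf u^{-1}(Y)$. If $\dim F>\dim Y-\operatorname{codim}L$, then $\mathbf u(F)$ lies in a proper weakly special subvariety of $\mathcal A^m$.

By [G1, Proposition 1.1], a weakly special subvariety of $\mathcal A^m$ lies over a weakly special subvariety of $M$. Up to a finite cover of that base, it is a translate of an abelian subscheme by a torsion section and a constant section of the isotrivial part. We need one consequence.

> **(WS)** Suppose $s\in M$ is Hodge generic and $y_1,\dots,y_m\in\mathcal A_s$ are linearly independent over $\mathbb Z$. Then every proper weakly special subvariety through $(y_1,\dots,y_m)$ lies in the fibre over $s$.

Indeed, since $\mathrm{PGSp}_{2g}$ is simple, the only weakly special subvarieties of $M$ through $s$ are $\{s\}$ and $M$. Over $M$ there is no isotrivial part, and the geometric generic fibre of $\mathcal A$ has endomorphism ring $\mathbb Z$. So a proper weakly special subvariety that dominates $M$ satisfies a nontrivial integral relation $\sum n_ay_a=0$.

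### 4.2 Setting up the family

We may take $k$ to be the least gonality of a curve on the very general member of $T$. By the usual countability and spreading-out argument, there are:

* a smooth irreducible variety $S$ with $\dim S=\dim T$, and an unramified map $S\to M$ whose very general point is Hodge generic;
* a smooth projective family $\mathcal C\to S$ of connected curves;
* a finite $S$-morphism $\varphi:\mathcal C\to\mathbb P^1\times S$ of degree $k$;
* an $S$-morphism $f:\mathcal C\to\mathcal A_S$ that is nonconstant on each fibre.

Summing $f$ over the fibres of $\varphi$ gives a map $\mathbb P^1\times S\to\mathcal A_S$. It is constant along $\mathbb P^1$, so it comes from a section $\sigma$ of $\mathcal A_S$. Replacing $f$ by $kf-\sigma$, we may assume this sum is zero.

Over the complement of the branch locus of $\varphi$, the orderings of the fibres form a finite étale cover. Let $Z$ be a connected component of it, so that $\dim Z=\dim S+1$. Applying $f$ to the ordered points gives sections $x_1,\dots,x_k\in\mathcal A(Z)$ with $\sum x_i=0$.

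The section $x_1$ is not torsion, since it is nonconstant on the fibres of $Z\to S$. Choose a basis $y_1=x_1,y_2,\dots,y_m$ of the span of the $x_i$ in $\mathcal A(Z)\otimes\mathbb Q$ from among the $x_i$. Then
$$1\le m\le k-1,\qquad x_i=\sum_ac_{ia}y_a\quad\text{in }\mathcal A(Z)\otimes\mathbb Q,$$
where the rational matrix $c=(c_{ia})$ has rank $m$. Let $Y$ be the Zariski closure of the image of $(y_1,\dots,y_m):Z\to\mathcal A^m$. Then $\dim Y\le\dim Z$.

Take a small connected, simply connected open set $Z^\circ\subset Z$, identified with an open subset of $\mathbb C\times S\subset\mathbb P^1\times S$. Let $\partial$ be the coordinate vector field along $\mathbb C$. Lift $(y_1,\dots,y_m)$ to a holomorphic map
$$(\tau,z_1,\dots,z_m):Z^\circ\to\mathfrak H_g\times(\mathbb C^g)^m,\qquad z_a=(z_{a1},\dots,z_{ag}).$$
After shrinking $Z^\circ$, the matrix $\tau$ depends only on the point of $S$.

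For Hodge generic $s$, the variety $\mathcal A_s$ is simple, so $\operatorname{Jac}(\mathcal C_s)\to\mathcal A_s$ is surjective. A nonzero holomorphic one-form on $\mathcal A_s$ therefore pulls back to a nonzero form on $\mathcal C_s$. After shrinking $Z^\circ$ again, we may assume that
$$\partial z_{11}\text{ vanishes nowhere on }Z^\circ.\tag{10}$$
Since $S\to M$ is unramified, the lift is then an immersion.

Let $\tau'\in\mathbb C^{2g-1}$ list the independent entries in the first two rows of $\tau$. Define
$$\Psi=\bigl(\tau',\ (z_{a1},z_{a2})_{a=1}^m\bigr):Z^\circ\to\mathbb C^{2g-1+2m}.$$
Shrink $Z^\circ$ once more so that $\Psi$ has constant rank.

### 4.3 Two lemmas

**Lemma 6.** *If $\dim Z\ge2g-1+2m$, then $\Psi$ is a submersion.*

*Proof.* Choose a very general point $o\in Z^\circ$, lying over $s\in S$. Then $s$ is Hodge generic. The points $y_a(o)$ are linearly independent over $\mathbb Z$, because each nontrivial integral combination of the $y_a$ vanishes only on a proper closed subset of $Z$.

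Suppose $\Psi$ is not a submersion. Let $F_0$ be a small connected neighbourhood of $o$ in its fibre under $\Psi$. It is a manifold with
$$\dim F_0>\dim Z-(2g-1+2m)\ge0.$$
Its lift lies in $L\cap\mathbf u^{-1}(Y)$, where $L$ is the affine subspace of codimension $2g-1+2m$ obtained by fixing the coordinates that occur in $\Psi$. Apply (AS) to a component containing this lift, and then apply (WS). We find that $\tau$ is constant on $F_0$.

Thus $F_0$ is a positive-dimensional submanifold of the curve $Z_s$, so $\partial$ is tangent to it. But $z_{11}$ is constant on $F_0$, which contradicts (10). ∎

**Lemma 7.** *$\Psi$ is not a submersion.*

*Proof.* Suppose it is. Then $\tau'$ is a submersion on an open subset of $S$. Let $D$ be a small connected piece of one of its level sets, and let $Z_D^\circ$ be the preimage of $D$ in $Z^\circ$. Both are manifolds, and the $2m$ forms $dz_{a1},dz_{a2}$ are pointwise linearly independent on $Z_D^\circ$.

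Write $\mathcal A_D=(D\times\mathbb C^g)/(\mathbb Z^g+\tau\mathbb Z^g)$, with coordinates $\zeta_1,\dots,\zeta_g$ on $\mathbb C^g$. The first two rows of $\tau$ are constant on $D$, so lattice translations change $\zeta_1$ and $\zeta_2$ by constants. Hence
$$\eta=d\zeta_1\wedge d\zeta_2$$
is a well-defined holomorphic two-form on the total space $\mathcal A_D$.

The trace of a holomorphic form under a finite surjective map of complex manifolds is holomorphic. So the trace of $f^*\eta$ under $\mathcal C_D\to\mathbb P^1\times D$ is a holomorphic two-form on $\mathbb P^1\times D$. Since $H^0(\mathbb P^1,\Omega^1)=0$, its contraction with $\partial$ is zero.

On $Z_D^\circ$ this trace equals $\sum_ix_i^*\eta$. A lift of $x_i$ differs from $\sum_ac_{ia}z_a$ by $\mu+\tau\mu'$ for fixed $\mu,\mu'\in\mathbb Q^g$. The first two coordinates of this difference are constant over $D$. Therefore
$$\sum_ix_i^*\eta=\sum_{a,b}G_{ab}\,dz_{a1}\wedge dz_{b2},\qquad G=c^{\mathsf T}c.$$
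Contract with $\partial$ and read off the coefficient of $dz_{b2}$. This gives $\sum_aG_{ab}\,\partial z_{a1}=0$ for every $b$. The matrix $G$ is positive definite, so $\partial z_{11}=0$. This contradicts (10). ∎

### 4.4 Conclusion

Lemmas 6 and 7 give $\dim Z\le2g-2+2m$. Since $\dim Z=\dim T+1$ and $m\le k-1$,
$$\dim T\le2g+2k-5.$$
For $T=\mathcal A_g$ we have $\dim T=g(g+1)/2$, which gives $k\ge(g-1)(g-2)/4+2$. The degree of irrationality is at least the covering gonality, as one sees by pulling back general lines. ∎
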